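\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{say}[thm]{}

\newcommand{\p}{{\mathbb P}}
\renewcommand{\o}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\nec}{\overline{NE}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}

\begin{document}

\title{Mukai's conjecture in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Kobayashi and Ochiai \cite{kob-o} showed that the anticanonical class of
a complex Fano $n$-fold is divisible by at most $n+1$, and that only
$\p^n$ attains this bound. Mukai \cite{mukai} conjectured an extension
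that takes the Picard number $\rho$ into account: if $-K_X$ is divisible
by $j$ then $\rho(j-1)\leq n$, with equality only for
$(\p^{j-1})^\rho$. Following \cite{wis}, the paper \cite{bcdd} proposed
replacing $j$ by the {\it pseudoindex} $\iota$, the least anticanonical
degree of a rational curve. Special cases were treated in
\cite{bcdd, aco, no}. Over ${\mathbb C}$, both conjectures were recently
proved in \cite{openai} by means of Gromov--Witten theory; see also
\cite{li}.

In positive characteristic, the case $\rho=1$ of Mukai's conjecture is a
theorem of Kachi and Koll\'ar \cite{kk}. Here we prove the conjecture for
all $\rho$, together with the inequality for the pseudoindex. The main
obstacle is that, in characteristic $p$, even curves through a general
point can move in larger families than deformation theory predicts. We
get around it by applying bend--and--break to formal discs, whose
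deformations are unobstructed. The proof uses no Gromov--Witten
invariants, and it does not assume that $X$ carries a free rational curve.

Throughout, $k$ is an algebraically closed field of any characteristic.
We write $N_1(X)$ for the real vector space of curves modulo numerical
equivalence.

\begin{thm}\label{main.thm}
Let $X$ be a smooth Fano variety over $k$ of dimension $n\geq 1$, Picard
number $\rho$ and pseudoindex $\iota$.
\begin{enumerate}
\item We have $\rho(\iota-1)\leq n$.
\item If $-K_X\equiv jH$ for an ample divisor $H$, then
$\rho(j-1)\leq n$. Equality holds iff $X\cong(\p^{j-1})^\rho$.
\end{enumerate}
\end{thm}

The inequality comes from the following existence theorem, in which $X$
need not be Fano.

\begin{thm}\label{cycle.thm}
Let $X$ be a smooth projective variety over $k$ and
$\Phi\subset\nec(X)$ a closed extremal face such that $-K_X$ is positive
on $\Phi\setminus\{0\}$. Let $T\subset X$ be a connected union of finitely
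many rational curves whose classes lie in $\Phi$ and span a space of
dimension $r\geq 1$. Let $x\in T$.

Then there is a closed subvariety $Y\subset X$ such that every $y\in Y$ is
joined to $x$ by a connected effective 1--cycle $\gamma$ with the following
properties.
\begin{enumerate}
\item The components of $\gamma$ are rational curves with classes in $\Phi$.
\item These classes span a space of dimension at least $r$.
\item $(-K_X\cdot\gamma)\leq\dim Y+r$.
\end{enumerate}
\end{thm}

Mori \cite{mori} found a rational curve of anticanonical degree at most
$n+1$ through every point of a Fano $n$-fold. The first corollary extends
this to all directions in $N_1(X)$ at once. The second is a relative
form of Mukai's inequality, for which we know no reference even over
${\mathbb C}$.

\begin{cor}\label{fano.cor}
Every point of a smooth Fano $n$-fold $X$ lies on a connected effective
1--cycle of anticanonical degree at most $n+\rho$ whose components are
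rational and span $N_1(X)$.
\end{cor}

\begin{cor}\label{rel.cor}
Let $g:X\to S$ be a morphism of projective varieties with $X$ smooth and
$-K_X$ $g$-ample. Assume that $(-K_X\cdot C)\geq\iota$ for every rational
curve $C$ contracted by $g$. If a fiber $X_s$ contains a connected union
of rational curves spanning an $r$-dimensional subspace of $N_1(X)$, then
$r(\iota-1)\leq\dim X_s$.
\end{cor}

It is expected that equality in (\ref{main.thm}.1) already forces $X$ to
be a product of projective spaces. We do not prove this in positive
characteristic. For $\rho=1$ it is the conjecture of Mori and Mukai
recalled in \cite{kk} and proved over ${\mathbb C}$ in \cite{cmsb}. In
every characteristic, equality does produce $\rho$ numerically independent
unsplit covering families of degree $\iota$; see (\ref{step1}). Over
${\mathbb C}$ these give the product structure by \cite{occh}.
\medskip

The form of (\ref{fano.cor}) was suggested by \cite{openai}, where $\rho$
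independent curve classes of total degree at most $n+\rho$ are found over
${\mathbb C}$ when $\iota\geq 2$; see \cite[Sec.~2]{li} for the statement.
As in \cite{jlr}, we compare the dimension spent in breaking a curve with
the degree that breaks off. The use of Weierstrass polynomials to obtain
finite dimensional spaces of discs is modeled on \cite{g-k, drinfeld}.

The plan is as follows. We construct a large family of discs $f$ with
$f(0)=x$. Each divisor on $X$ gives a rational function on the parameter
space. By following the zeros and poles of these functions $r$ times, we
reach a locus of codimension at most $r$ over which $r$ independent
rational curves break off at the origin. A dimension count then bounds
their degree.

\begin{say}[Discs]\label{discs}{\ }

Fix $x\in X$ and set $n=\dim X$. Choose an embedding $X\subset\p^M$ and
coordinates such that $x=(1:0:\dots:0)$ and
$$
\pi=(x_0:\dots:x_n):X\to\p^n
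$$
is a finite morphism, \'etale at $x$. Let $L$ be the divisor $(x_0=0)$ and
$R$ the ramification divisor of $\pi$. Call a divisor {\it admissible} if
its support misses $x$. We represent $-K_X$ by the admissible divisor
$(n+1)L-R$.

Let $(A,\fm)$ be a complete Noetherian local $k$-algebra with residue
field $k$. A monic polynomial in $A[t]$ is {\it distinguished} if it
reduces to a power of $t$ modulo $\fm$. A {\it family of discs} of degree
$e$ over $A$ is a solution
$$
P=(P_0,\dots,P_M)\in A[[t]]^{M+1}
$$
of the homogeneous equations of $X$ such that $P_0$ is a distinguished
polynomial of degree $e$ and $P_i\equiv 0$ modulo $\fm$ for $i\geq 1$.

For an $A$-algebra $B$ set $\Delta_B=\spec(A[[t]]\otimes_AB)$. If $Q$ is
distinguished then $\o(\Delta_B)/(Q)=B[t]/(Q)$ by Weierstrass division.
Applying this to the powers of $Q$, we see that $\Delta_B$ and the affine
line over $B$ have the same completion along $(Q=0)$.

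Let $\fp\subset A$ be a prime with residue field $\kappa$. The ideal
$(P_0,\dots,P_M)$ of $\o(\Delta_\kappa)$ is generated by a monic factor
$b_\fp\in\kappa[t]$ of $P_0$. Since $\pi$ is a morphism, it is also
generated by $P_0,\dots,P_n$. The roots of $b_\fp$ are the {\it base
points}. Dividing $P$ by $b_\fp$ gives a morphism
$$
f_\fp:\Delta_\kappa\to X.
$$

Let $D$ be an effective admissible divisor. Choose a form $G$ that
vanishes on $D$ and not at $x$. Then $G(P)$ is a unit times a
distinguished polynomial $Q$ of degree $e\deg G$. Hence $f_\fp^*D$ is
defined by a monic factor $q_{D,\fp}\in\kappa[t]$ of $Q$. Set
$$
(D\cdot f_\fp)=\deg q_{D,\fp}.
$$
We extend $q_{D,\fp}$ multiplicatively, and $(D\cdot f_\fp)$ additively, to
all admissible divisors. For instance $q_{L,\fp}=P_0/b_\fp$. All of this is
compatible with extensions of $A$.

If $A$ is a domain, we write $f$ and $q_D$ for the objects at the generic
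point. We say that $f$ has {\it class} $\beta\in N_1(X)$ if
$(D\cdot f)=(D\cdot\beta)$ for all admissible $D$.
\end{say}

\begin{lem}\label{break.lem}
Assume that $A$ is a domain, that $f$ has no base points and that
$f(0)=x$. Let $v$ be a discrete valuation of the fraction field of $A$,
nonnegative on $A$, with center $\fp$. Then there are an algebraically
closed field $\Omega\supset\kappa(\fp)$ and connected effective
1--cycles $\gamma_c$ on $X_\Omega$, for $c\in\Omega$, with rational
components and the following properties.
\begin{enumerate}
\item $\gamma_c\neq 0$ iff $b_\fp(c)=0$.
\item $(D\cdot f)=(D\cdot f_\fp)+\sum_c(D\cdot\gamma_c)$ for every
admissible $D$.
\item If $\gamma_0\neq 0$ then it passes through $x$ and $f_\fp(0)$.
\item If an admissible divisor $D$ has degree $0$ on every component of
$\gamma_0$, then $v(q_D(0))=0$.
\end{enumerate}
\end{lem}

Proof. Dominate the valuation ring by $\Omega[[s]]$ with $\Omega$
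algebraically closed. Suppose that $c\in\Omega$ is a root modulo $s$ of a
distinguished polynomial $Q$; for all other $c$ set $\gamma_c=0$. We have
a homomorphism
$$
A[[t]]\to\varprojlim A[t]/(Q^j)\to\Omega[[s,t-c]].
$$
Thus $P$ defines a rational map from $\spec\Omega[[s,t-c]]$ to $X$.
Resolve it by blowing up points, obtaining $h:\Sigma\to X$. Write
$\ddiv(s)=B+E$ on $\Sigma$, where $B$ is the birational transform of
$(s=0)$ and $E$ is exceptional. Set $\gamma_c=h_*E$. The restriction of $h$
to $B$ is the germ of $f_\fp$ at $c$.

Let $D$ be effective and admissible. As a monic factor of a distinguished
polynomial, $q_D$ has coefficients in $\Omega[[s]]$. The divisors
$\ddiv(q_D)$ and $h^*D$ agree where $s\neq 0$, and neither contains $B$.
Hence
$$
\ddiv(q_D)=h^*D+E_D\quad\mbox{with $E_D$ exceptional.}
$$
Intersecting with $\ddiv(s)$ gives
$$
\ord_c(q_D\bmod s)=\ord_cq_{D,\fp}+(D\cdot\gamma_c).
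$$
Summing over $c$ proves (2). For $D=L$ we get
$(L\cdot\gamma_c)=\ord_cb_\fp$, which proves (1).

Now let $c=0$. The birational transform of $(t=0)$ is mapped to $x$. If
$E\neq 0$, both this curve and $B$ meet $E$, giving (3). The displayed
formula for $\ddiv(q_D)$ extends additively to all admissible $D$. Under
the assumption of (4), $E_D$ has degree $0$ on every exceptional curve, so
$E_D=0$ by negative definiteness. The support of $h^*D$ misses the
birational transform of $(t=0)$. Hence $q_D(0)$ is a unit.\qed
\medskip

Take $A=k[[s]]$ and $\fp=\fm$ in (\ref{break.lem}). Then $b_\fm=t^e$ and
$f_\fm$ is constant, so $f$ has a class, namely that of $\gamma_0$. The
next lemma produces such discs with sufficiently general class.

\begin{lem}\label{exist.lem}
Let $x\in T\subset X$ be as in (\ref{cycle.thm}). Let finitely many linear
subspaces of $N_1(X)$ be given, none of which contains all the components
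of $T$. Then there is a family of discs over $k[[s]]$ such that
\begin{enumerate}
\item $f$ has no base points and $f(0)=x$,
\item the class $\beta$ of $f$ is nonzero, lies in $\Phi$ and lies in none
of the given subspaces, and
\item $P_1,\dots,P_n$ are polynomials in $t$.
\end{enumerate}
\end{lem}

Proof. Walk through $T$ from $x$ back to $x$, visiting every component and
allowing repetitions. This gives a chain $C=C_1\cup\dots\cup C_l$ of smooth
rational curves and a surjection $\varphi:C\to T$, nonconstant on each
$C_i$, together with smooth points of $C$ on $C_1$ and on $C_l$ that map
to $x$. We take these two points to be distinct.

For $b\geq 2$ consider the smooth toric surface with rays
$v_0,\dots,v_{l+1}$ satisfying $v_{i-1}+v_{i+1}=bv_i$. It is the minimal
resolution of an affine toric surface $V$. Identify its exceptional curve
with $C$ in such a way that the noncompact boundary curves $C_0,C_{l+1}$
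meet $C$ at the two chosen points. Extend $\varphi$ by sending
$C'=C_0+C_{l+1}$ to $x$. The obstruction to extending a morphism from
$C'+jC$ to $C'+(j+1)C$ lies in
$$
H^1\bigl(C,\varphi^*T_X(-C'-jC)\bigr).
$$
The twist has degree at least $j(b-2)-2$ on each $C_i$. So for $b\gg 1$
these groups vanish for all $j\geq 1$. By Grothendieck's existence
theorem, $\varphi$ extends to the resolution of $\spec\hat\o_{V,0}$,
still sending $C'$ to $x$.

The sublattice generated by $v_0,v_{l+1}$ defines a finite morphism
$\mu:{\mathbb A}^2\to V$ that takes $(s=0)$ to $C_0$ and $(t=0)$ to
$C_{l+1}$. Composing, we get a morphism from the punctured spectrum of
$k[[s,t]]$ to $X$ that contracts both axes to $x$. It is given by power
series $P_i$ without common factor, and $st$ divides $P_i$ for $i\geq 1$.
By Weierstrass preparation we may assume that $P_0$ is distinguished.
Thus (1) holds.

Let $w$ be the monomial with $\ddiv(w)=\sum a_iC_i$, where
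$$
a_{l+1}=0,\qquad a_l=1,\qquad a_{i-1}=ba_i-a_{i+1}.
$$
Then $\mu^*w=s^{a_0}$ and $\deg\mu=a_0$. If $D$ is admissible, then
$\varphi^*D$ misses $C_0$, and the projection formula gives
$$
(D\cdot f)=(\varphi^*D\cdot\ddiv(w))=\sum_{i=1}^la_i(D\cdot\varphi_*C_i).
$$
So $\beta=\sum_{i=1}^la_i\varphi_*C_i\in\Phi$. A linear form that does not
vanish on every $\varphi_*C_i$ is nonzero on $\beta$ for $b\gg 1$, because
$a_{i+1}/a_i\leq 1/(b-1)$ and the first nonzero term dominates. This
gives (2).

To achieve (3) we truncate. Since $\pi$ is \'etale at $x$, there are forms
$G_{n+1},\dots,G_M$ that vanish on $X$ and define it near $x$, such that
$J=\det(\partial G_i/\partial x_j)_{i,j>n}$ is nonzero at $x$. Then
$\delta=J(P)$ is not divisible by $s$. Choose effective admissible divisors
$D_\nu$ whose classes span $N^1(X)$ and whose sum is numerically a multiple
of $L$. Set $Q=tP_0\prod q_{D_\nu}$. By Weierstrass division there are
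polynomials in $t$
$$
P'_i\equiv P_i\mod s\delta^2Q\qquad(1\leq i\leq n).
$$
This substitution changes $\delta$ by a unit and makes each $G_j$
divisible by $s\delta^2Q$. By Newton's lemma \cite[III.4.5]{bourbaki} there
are $P'_j\equiv P_j$ modulo $sQ$, for $j>n$, such that
$P'=(P_0,P'_1,\dots,P'_M)$ solves the equations $G_j$. The corresponding
point of $\p^M$ over the local ring $k[[s,t]]_{(s)}$ reduces to $x$, so it
lies on $X$.

Thus $P'$ is a family of discs, and it satisfies (1) because $tP_0$
divides $Q$. Its generic disc $f'$ agrees with $f$ on $(Q=0)$, so
$(D_\nu\cdot f')\geq(D_\nu\cdot f)$ for every $\nu$. Both discs have a
class, and $(L\cdot f')=(L\cdot f)$. Hence all these inequalities are
equalities and $f'$ has class $\beta$.\qed

\begin{say}[The parameter space]\label{param}{\ }

Fix a family as in (\ref{exist.lem}), of degree $e=(L\cdot\beta)$. Let $a$
be the degree of a form that vanishes on $R$ and not at $x$. Choose
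$N\geq(a+1)e$ at least as large as the degrees of its polynomials
$P_1,\dots,P_n$.

Now let $P_0$ be the general monic polynomial of degree $e$, and let
$P_1,\dots,P_n$ be general polynomials of degree $N$ without constant
term. Let $(S,\fm)$ be the power series ring over $k$ in their
coefficients, so $\dim S=e+nN$. In the ring
$$
S\{t\}=\varprojlim\,(S/\fm^i)((t))
$$
the element $P_0$ is invertible and the $P_i/P_0$ are topologically
nilpotent. We have $\hat\o_{X,x}=k[[x_1/x_0,\dots,x_n/x_0]]$. Therefore
$x_i/x_0\mapsto P_i/P_0$ defines a morphism
$$
\tau:\spec S\{t\}\to X
$$
whose image lies in the \'etale locus of $\pi$. For $j>n$ set
$P_j=P_0\,\tau^*(x_j/x_0)$. Let $I\subset S$ be the ideal generated by the
coefficients of the negative powers of $t$ in these $P_j$. Then $P$ is a
family of discs over $S/I$. We note that $S\{t\}/IS\{t\}=(S/I)\{t\}$ by the
Artin--Rees lemma.

Since $\pi$ is \'etale at $x$, the series $P_j$ with $j>n$ of any family of
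discs are determined by $P_0,\dots,P_n$ in just this way. So the family of
(\ref{exist.lem}) is induced by a homomorphism $S/I\to k[[s]]$. Let
$\fp_0\subset S$ be the kernel of $S\to k[[s]]$. Finally, $k^*$ acts on
$S/I$ by
$$
P(t)\mapsto\lambda^{-e}P(\lambda t).
$$
\end{say}

The next lemma says that this space has no excess dimension. The large
number $N$ is what makes its second part true.

\begin{lem}\label{dim.lem} With the above notation:
\begin{enumerate}
\item $I$ has a minimal prime $\fq_0\subset\fp_0$ such that
$$
\dim S/\fq_0\geq n(N-e)+(-K_X\cdot\beta).
$$
\item Let $\fp\supset I$ be any prime, $Y\subset X$ the closure of the
point $f_\fp(0)$, and $\nu$ the number of distinct nonzero roots of
$b_\fp$. Then
$$
\dim S/\fp\leq n(N-e)+(-K_X\cdot f_\fp)+\dim Y+\nu.
$$
\end{enumerate}
\end{lem}

Proof. (1) Let $(S',\mathfrak n,\kappa)$ be the localization of $S$ at
$\fp_0$, and set $I'=IS'$. We form $\Delta_B$ from $S[[t]]$. Since
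$b_{\fp_0}=1$, the polynomials $P_0,\dots,P_n$ define a morphism
$g:\Delta_B\to\p^n$ for every Artinian quotient $B\neq 0$ of $S'$.

We claim that $g$ has a lifting to $X$ extending $f_{\fp_0}$ iff $IB=0$. If
$IB=0$ then $P$ gives such a lifting. Conversely, let $h$ be one. Over
$S\{t\}\otimes_SB$, the morphisms $h$ and $\tau$ are liftings of $g$ that
agree modulo a nilpotent ideal and land in the \'etale locus of $\pi$. So
they coincide. Hence the image of $P_j$ in $S\{t\}\otimes_SB$ comes from
$h^*x_j\in S[[t]]\otimes_SB$. Taking coefficients of negative powers of
$t$ gives $IB=0$.

Choose $i$ such that $I'\cap\mathfrak n^i\subset\mathfrak nI'$, and set
$$
B=S'/(I'+\mathfrak n^i),\qquad B'=S'/(\mathfrak nI'+\mathfrak n^i).
$$
The kernel of $B'\to B$ is $V=I'/\mathfrak nI'$. Since $\Delta_{B'}$ is
affine and $X$ is smooth, the lifting over $B$ extends to some morphism
$h:\Delta_{B'}\to X$. The difference between $\pi h$ and $g$ lies in
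$H^0(\Delta_\kappa,g^*T_{\p^n})\otimes_\kappa V$. We can change it by any
element of $H^0(\Delta_\kappa,f_{\fp_0}^*T_X)\otimes_\kappa V$. So the
obstruction to lifting $g$ lies in ${\mathcal C}\otimes_\kappa V$, where
$$
{\mathcal C}=\operatorname{coker}\bigl(d\pi:f_{\fp_0}^*T_X\to g^*T_{\p^n}\bigr),
\qquad\dim_\kappa{\mathcal C}=(R\cdot\beta).
$$
Thus $g$ lifts over $B'/V_0$ for a subspace $V_0\subset V$ of dimension at
most $(R\cdot\beta)$. The claim forces $V_0=V$. So $I'$ is generated by
$(R\cdot\beta)$ elements, and Krull's theorem gives
$$
\dim S/\fq_0\geq e+nN-(R\cdot\beta)=n(N-e)+(-K_X\cdot\beta).
$$

(2) Let $\kappa=\kappa(\fp)$, $b=b_\fp$ and $g=\pi f_\fp$. Write
$P_i=b\bar P_i$ and $\bar e=e-\deg b$. Let ${\mathcal D}$ be the space of
those $\kappa$-linear combinations of the partial derivatives of $S$ that
kill $\fp$. Since $S_\fp$ is regular, this imposes at most
$\operatorname{ht}\fp$ conditions. Hence
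$\dim_\kappa{\mathcal D}\geq\dim S/\fp$. Each $\partial\in{\mathcal D}$
extends coefficientwise to a derivation of $\o(\Delta_\kappa)$ with
$\partial t=0$. It is determined by $\partial b$ and by
$$
\partial\bar P=(\partial\bar P_0,\dots,\partial\bar P_n)\in
{\mathcal V}:=\kappa[t]_{<\bar e}\oplus\bigl(\kappa[t]_{\leq N-\deg b}\bigr)^n,
$$
where the subscripts bound the degree. The coefficients of $b$ generate a
field of transcendence degree at most $\nu$ over the perfect field $k$.
So $\partial b$ ranges over a space of dimension at most $\nu$.

The derivation $\partial$ defines a section of $f_\fp^*T_X$ whose value at
$t=0$ is tangent to $Y$. Let ${\mathcal T}$ be the module of all sections
with this tangency property, and set
$$
{\mathcal C}'=H^0(\Delta_\kappa,g^*T_{\p^n})/d\pi({\mathcal T}).
$$
This module is killed by $tq_{R,\fp}$ and has dimension
$(R\cdot f_\fp)+n-\dim Y$. The Euler sequence presents $g^*T_{\p^n}$ as
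$\o^{n+1}/\o\cdot(\bar P_0,\dots,\bar P_n)$. It gives a map
${\mathcal V}\to{\mathcal C}'$, and $\partial\bar P$ lies in the kernel.

This map is onto. Indeed, represent an element of ${\mathcal C}'$ by $n+1$
polynomials. Subtract a multiple of $(\bar P_0,\dots,\bar P_n)$ so that the
first has degree less than $\bar e$. Then reduce the others modulo
$tq_{R,\fp}$, which brings their degrees down to at most $ae\leq N-e$.
Since $\dim{\mathcal V}=(n+1)\bar e+n(N-e)+n$, the kernel has dimension
$$
n(N-e)+(n+1)\bar e-(R\cdot f_\fp)+\dim Y.
$$
As $\bar e=(L\cdot f_\fp)$, this proves (2).\qed

\begin{say}[Proof of (\ref{cycle.thm})]{\ }

Only finitely many integral classes in $\Phi$ have anticanonical degree at
most $n+r$. By (\ref{exist.lem}) we can therefore choose $\beta$ with the
following property.
\begin{enumerate}
\item[($*$)] If $\beta$ lies in a subspace spanned by such classes, then
this subspace contains every component of $T$.
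\end{enumerate}

Let $A$ be the normalization of the ring $S/\fq_0$ of (\ref{dim.lem}.1).
It is a complete local domain with residue field $k$. The group $k^*$ is
divisible, so it acts trivially on every finite set on which it acts. In
particular it fixes $\fq_0$ and acts on $A$.

The generic disc $f$ of $A$ has no base points, since this is an open
condition that holds at $\fp_0$. The point $f(0)$ lies in the finite set
$\pi^{-1}(\pi(x))$ and specializes to $x$, so $f(0)=x$. By
(\ref{break.lem}.2), applied over $\fp_0$, the class of $f$ is $\beta$.

Let $\Lambda$ be a group of admissible divisors that maps isomorphically
onto the lattice of divisors modulo numerical equivalence. For
$D\in\Lambda$ set
$$
z_D=q_D(0)\in\operatorname{Frac}(A)^*.
$$
The map $D\mapsto z_D$ is a homomorphism, and $\lambda\in k^*$ multiplies
$z_D$ by $\lambda^{-(D\cdot\beta)}$.

Starting with $A_0=A$ and $\Lambda_0=\Lambda$, we construct normal complete
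local domains $A_j$ with $k^*$-action and subgroups
$\Lambda_j\subset\Lambda$. For $D\in\Lambda_j$, the function $z_D$ will
restrict to a nonzero element of $\operatorname{Frac}(A_j)$ with the same
transformation rule.

Suppose that $j<r$ and that $(D\cdot\beta)\neq 0$ for some
$D\in\Lambda_j$. Then $z_D$ is not a unit of $A_j$, since $k^*$ acts
trivially on the residue field. By normality $z_D$ has a zero or a pole
along some height 1 prime $\fq$. There are finitely many such primes, so
$\fq$ is $k^*$-invariant. Let $A_{j+1}$ be the normalization of $A_j/\fq$,
and set
$$
\Lambda_{j+1}=\{D\in\Lambda_j:\ord_\fq z_D=0\}.
$$
At each step the dimension of the ring and the rank of the group both drop
by 1.

The process stops after $h\leq r$ steps. The annihilator
$U\subset N_1(X)$ of $\Lambda_h$ has dimension $h$, and
$$
\mbox{either}\quad h=r\quad\mbox{or}\quad\beta\in U.
$$
In both cases $h\geq 1$. Let $w$ be the composite of the $h$ valuations
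$\ord_\fq$. Its center on $A$ is $\fp=\ker(A\to A_h)$, and
$\dim A/\fp=\dim A-h$. Moreover $w(z_D)=0$ iff $D\in\Lambda_h$.

We now replace $w$ by a discrete valuation. Consider the subspaces
$W\subset N_1(X)$ that are spanned by classes of curves of $L$-degree at
most $e$ and do not contain $U$, including the zero subspace. They are
finite in number. For each one choose $D_W\in\Lambda\setminus\Lambda_h$
vanishing on $W$, with its sign chosen so that $w(z_{D_W})>0$. The ring
generated by $A$ and these $z_{D_W}$ is Noetherian and is contained in the
valuation ring of $w$. Its localization at the center of $w$ is dominated
by a discrete valuation ring of $\operatorname{Frac}(A)$. The resulting
valuation $v$ has center $\fp$ on $A$, and $v(z_{D_W})>0$ for every $W$.

Apply (\ref{break.lem}) to $v$, and let $W_0$ be the span of the components
of $\gamma_0$. These have $L$-degree at most $e$. By (\ref{break.lem}.4),
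$W_0$ is none of the above subspaces $W$. Therefore
$$
W_0\supset U,
$$
and in particular $\gamma_0\neq 0$.

By (\ref{break.lem}.2), the class $\beta-\sum\gamma_c$ is nonnegative on
every effective admissible divisor, hence on every ample divisor. So it
lies in $\nec(X)$. Since $\Phi$ is extremal, the components of all the
$\gamma_c$ have classes in $\Phi$. Thus $(-K_X\cdot\gamma_c)\geq 1$ for
each of the $\nu$ nonzero roots $c$ of $b_\fp$. Let $Y$ be the closure of
$f_\fp(0)$. The two parts of (\ref{dim.lem}) now give
\begin{align*}
(-K_X\cdot\beta)-h&\leq(-K_X\cdot f_\fp)+\dim Y+\nu\\
&\leq(-K_X\cdot\beta)-(-K_X\cdot\gamma_0)+\dim Y.
\end{align*}
That is,
$$
(-K_X\cdot\gamma_0)\leq\dim Y+h\leq n+r.
$$
If $h=r$ then $\dim W_0\geq r$. Otherwise $\beta\in W_0$, and
$\dim W_0\geq r$ by ($*$).

By (\ref{break.lem}.3), $\gamma_0$ joins $x$ to the generic point of $Y$.
Specializing it gives the required cycle for every $y\in Y$. Its components
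may break further, but the pieces are rational, their classes stay in
$\Phi$, and their span can only grow.\qed
\end{say}

\begin{say}[Proof of (\ref{fano.cor}), (\ref{rel.cor}) and (\ref{main.thm}.1)]{\ }

If $X$ is Fano, then rational curves span $N_1(X)$ and $X$ is rationally
chain connected \cite[III.1.2, V.2.13]{ratbook}. So (\ref{cycle.thm})
applies at every point with $\Phi=\nec(X)$ and $r=\rho$. This gives
(\ref{fano.cor}). The cycle has at least $\rho$ components, so
$\rho\iota\leq n+\rho$, which is (\ref{main.thm}.1).

For (\ref{rel.cor}) let $\Phi$ be the face on which the pullback of an
ample divisor of $S$ vanishes. Then $Y\subset X_s$, so
$r\iota\leq\dim X_s+r$.\qed
\end{say}

It remains to prove (\ref{main.thm}.2). The inequality follows from
$j\leq\iota$, and $(\p^{j-1})^\rho$ attains it. So assume from now on that
$$
-K_X\equiv(m+1)H\qquad\mbox{and}\qquad n=\rho m.
$$
A rational curve of $H$-degree 1 is called a {\it line}. Lines form proper
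families. By bend--and--break \cite[II.5]{ratbook}, two distinct points lie
on only finitely many lines. We proceed in three steps.

\begin{say}[Step 1: Covering families of lines]\label{step1}{\ }

The arguments of this step are of the kind used in \cite{bcdd, aco}.
For a closed subset $Z\subset X$, let $N_1(Z,X)\subset N_1(X)$ be the span
of the curves in $Z$. For the class $\gamma$ of a line, let $\gamma(Z)$ be
the union of $Z$ and of all lines of class $\gamma$ that meet $Z$. It is
closed, and
\begin{equation}\label{span.eq}
N_1(\gamma(Z),X)\subset N_1(Z,X)+{\mathbb R}\gamma. \tag{a}
\end{equation}
Indeed, a curve in $\gamma(Z)$ that is not in $Z$ is the image of a curve
on a ruled surface whose fibers map to lines of class $\gamma$ and which
has a multisection mapping into $Z$.

Apply (\ref{cycle.thm}) with $r=\rho$. Since $\rho(m+1)=n+\rho$, we must
have $Y=X$, and each of the cycles is a sum of $\rho$ lines with
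independent classes. Lines have only finitely many classes. Hence
$X=\gamma_l(\cdots\gamma_1(x)\cdots)$ for some independent classes of lines
$\gamma_1,\dots,\gamma_l$. By (\ref{span.eq}) we have $l=\rho$, and
omitting any $\gamma_i$ gives a proper subset of $X$.

So there are morphisms $f_i:\p^1\to X$ of class $\gamma_i$ such that
$$
f_i(\infty)=f_{i+1}(0)\qquad\mbox{and}\qquad f_i(0)\neq f_i(\infty).
$$
Call such a sequence a chain. By \cite[II.1.2]{ratbook}, every component of
the scheme of chains has dimension at least
$$
\rho(m+1+n)-(\rho-1)n=2n+\rho.
$$
Fix the endpoints $y=f_1(0)$ and $y'=f_\rho(\infty)$. The node
$f_i(\infty)$ lies in
$$
\gamma_i(\cdots\gamma_1(y)\cdots)\cap\gamma_{i+1}(\cdots\gamma_\rho(y')\cdots),
$$
which is finite by (\ref{span.eq}). So the chains with given endpoints
form a family of dimension at most $\rho$, coming from the
reparametrizations of the $f_i$. Hence the endpoint map to $X\times X$ is
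dominant, and the lines of class $\gamma_1$ cover $X$. We may therefore
drop $f_1$ and attach a line of class $\gamma_1$ at the other end of the
chain. Repeating the argument shows that the lines of each class
$\gamma_i$ cover $X$.

It follows that, for $Z\neq\emptyset$,
\begin{equation}\label{grow.eq}
\dim\gamma_i(Z)\geq\dim Z+m\qquad\mbox{if }\gamma_i\notin N_1(Z,X). \tag{b}
\end{equation}
Indeed, the morphisms $f$ of class $\gamma_i$ with $f(0)\in Z$ and
$f(\infty)\neq f(0)$ form a family of dimension at least $\dim Z+m+1$.
Those with given $f(\infty)=y$ form a family of dimension at most 1,
because $Z\cap\gamma_i(y)$ is finite. Applying (\ref{span.eq}) and
(\ref{grow.eq}) repeatedly, we obtain that
\begin{equation}\label{bound.eq}
\dim Z\leq lm\quad\mbox{if $N_1(Z,X)$ lies in the span of $l$ of the $\gamma_i$.}
\tag{c}
\end{equation}
So far we have not used that $H$ is an integral divisor. This step thus
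also applies to $H=-K_X/\iota$ whenever equality holds in
(\ref{main.thm}.1).
\end{say}

\begin{say}[Step 2: Each family defines a $\p^m$-bundle]\label{step2}{\ }

Fix $i$ and write $\gamma=\gamma_i$. Let ${\mathcal M}\to X$ be the
projective scheme of pointed lines of class $\gamma$. It is the quotient of
the class $\gamma$ part of $\Hom(\p^1,X)$ by the free action of
$\aut(\p^1,0)$. It carries a $\p^1$-bundle ${\mathcal U}\to{\mathcal M}$
with a section $\sigma$ and a morphism $u:{\mathcal U}\to X$. Let $\psi$ be
the conormal bundle of $\sigma$.

By (\ref{bound.eq}) and bend--and--break, each fiber ${\mathcal M}_x$ has
dimension at most $m-1$. This is the expected dimension, so
${\mathcal M}\to X$ is flat with local complete intersection fibers
\cite[II.1.7]{ratbook}. Over ${\mathcal M}_x$ we have
$u^*H\sim\sigma+\psi$. Thus for a $d$-dimensional subvariety
$V\subset{\mathcal M}_x$,
$$
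(\psi^d\cdot V)=(u^*H^{d+1}\cdot{\mathcal U}_V)>0.
$$
Hence $\psi$ is ample on ${\mathcal M}_x$.

We first treat general $x$. By \cite[IV.4.16]{ratbook} there is a proper
morphism $X^0\to Z^0$, defined on a dense open subset of $X$, whose fibers
are the equivalence classes for chains of lines of class $\gamma$. The
chains can be taken of bounded length. We may assume that the morphism is
its own Stein factorization. By (\ref{span.eq}), (\ref{grow.eq}) and
(\ref{bound.eq}), its fibers have dimension $m$.

Let $F$ be the normalization of the reduced geometric generic fiber. By
\cite[Thm.~1.1]{tanaka}, $K_F+\Gamma\sim K_X|_F$ for an effective divisor
$\Gamma$, which is zero iff the generic fiber is geometrically normal. (In
characteristic zero, $\Gamma=0$.) Therefore
$$
(-K_F\cdot H^{m-1})\geq(m+1)(H^m\cdot F).
$$
We now use \cite[Lem.~8]{kk}. It states that a normal projective $m$-fold
$F$ with an ample Cartier divisor $H$ is $(\p^m,\o(1))$, provided that
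$(-K_F\cdot H^{m-1})>(m-1)(H^m)$ and an $(m-1)$-dimensional family of
curves of $H$-degree 1 passes through a smooth point. The lines through a
general point supply this family. So $F\cong\p^m$ and $\Gamma=0$. The
general fiber of $X^0\to Z^0$ is thus $\p^m$, with trivial normal bundle.
Consequently
\begin{equation}\label{mx.eq}
({\mathcal M}_x,\psi)\cong(\p^{m-1},\o(1)) \tag{d}
\end{equation}
for general $x$.

For arbitrary $x$, flatness gives $(\psi^{m-1}\cdot{\mathcal M}_x)=1$ and
$h^0({\mathcal M}_x,\psi)\geq m$. This implies (\ref{mx.eq}), by the
following standard induction. Let $V$ be a Cohen--Macaulay projective
scheme of pure dimension $d$, with an ample line bundle $\psi$ of degree 1
such that $h^0(\psi)\geq d+1$. Then $V$ is integral. If $d>0$, a member of
$|\psi|$ is $\p^{d-1}$ by induction. So $|\psi|$ is base point free and
gives a finite morphism of degree 1 onto $\p^d$, which is an isomorphism.

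Thus (\ref{mx.eq}) holds for every $x$. Each $\Hom(\p^1,X,0\mapsto x)$ is
then smooth of the expected dimension in class $\gamma$. This means that
$H^1(\p^1,f^*T_X(-1))=0$, so $f^*T_X$ is nef for every $f$ of class
$\gamma$.

Since $H^1(\p^{m-1},\o(1))=0$, the bundle
${\mathcal U}_x\to{\mathcal M}_x$ is the blow up of $\p^m$ at a point, with
exceptional divisor $\sigma$. So $u$ descends to a morphism
$\phi:\p^m\to X$ with image $\gamma(x)$ and $\phi^*H=\o(1)$. It is
birational onto its image, because $(\phi^*H)^m=1$.

Let $\ell\subset\p^m$ be a line that meets the open set where $\phi$ is an
immersion. Then
$$
d\phi:T_{\p^m}|_\ell\to\phi^*T_X|_\ell
$$
is an injection of sheaves. Both sides have degree $m+1$ and the target is
nef, so the cokernel has no torsion. Every point lies on such a line, so
$\phi$ is an immersion everywhere. Its normal bundle is nef of degree 0 on
every line, hence trivial on every line. Such a bundle is trivial: on the
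blow up of a point it descends to $\p^{m-1}$, and it is trivial on the
exceptional divisor.

Let $a\in\p^m$ and $y=\phi(a)$. The pointed lines through $a$ fill up the
irreducible variety ${\mathcal M}_y$. As $\phi$ is birational onto its
image, a general member of ${\mathcal M}_y$ determines $a$. So $\phi$ is a
closed embedding, and $\gamma(y)=\gamma(x)$.

We have partitioned $X$ into the subvarieties $\gamma(x)\cong\p^m$, each
with trivial normal bundle. The Hilbert scheme is smooth at these points.
A small deformation of $\gamma(x)$ is again a $\p^m$ whose lines have class
$\gamma$, so it is another member of the partition. The members therefore
form a smooth open subscheme $Z_i$ of the Hilbert scheme. The universal
family over $Z_i$ maps to $X$ by an \'etale bijection, hence
isomorphically. We obtain a $\p^m$-bundle
$$
q_i:X=\p(E_i)\to Z_i,\qquad E_i=q_{i*}\o_X(H),
$$
over a smooth projective variety, with fibers $\gamma_i(x)$.
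\end{say}

\begin{say}[Step 3: The product structure]\label{step3}{\ }

Let $C$ be a line of class $\gamma_j$ with $j\neq i$. We claim that
\begin{equation}\label{split.eq}
q_i^*E_i|_C\cong\o(1)^{m+1}. \tag{e}
\end{equation}
The $\p^m$-bundle $B=\p(q_i^*E_i|_C)$ over $C$ maps finitely onto
$\gamma_i(C)$, so $q_i^*E_i|_C$ is ample. By (\ref{span.eq}) and
(\ref{bound.eq}), the set
$$
q_j^{-1}\bigl(q_j(\gamma_i(C))\bigr)=\gamma_j(\gamma_i(C))
$$
has dimension at most $2m$. So the image of $B$ in $Z_j$ has dimension at
most $m$. The pullback to $B$ of an ample class of $Z_j$ is positive on the
fibers of $B\to C$, and zero on the section given by $C\subset X$. It is
therefore a positive multiple of $H-[\mbox{fiber}]$. Its top
self-intersection vanishes, which says that $\deg q_i^*E_i|_C=m+1$. This
proves (\ref{split.eq}).

Starting from a point, we construct morphisms $\phi_i:(\p^m)^i\to X$ with
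$\phi_i^*H=\o(1,\dots,1)$ that take the lines in the $j$-th factor to lines
of class $\gamma_j$. Suppose that $\phi_{i-1}$ is given. By
(\ref{split.eq}), the bundle $\phi_{i-1}^*(q_i^*E_i(-H))$ is trivial on all
lines in all factors, hence trivial. So
$$
(\p^m)^{i-1}\times_{Z_i}X\cong(\p^m)^i,
$$
and we let $\phi_i$ be the projection to $X$. The section defined by
$\phi_{i-1}$ corresponds to a surjection $\o^{m+1}\to\o$, so it is
constant. Thus the lines in the old factors keep their classes.

The morphism $\phi=\phi_\rho$ is finite. It maps each slice
$\Pi\cong\p^m$ in the $j$-th direction isomorphically onto a fiber of
$q_j$. We show that $\phi$ is \'etale.

Otherwise, among the nonzero tangent vectors $\xi=(\xi_1,\dots,\xi_\rho)$
killed by $d\phi$, at all points, choose one with the fewest nonzero
components. It has at least two. Pick $j$ with $\xi_j\neq 0$, and let $\Pi$
be the slice in the $j$-th direction through the base point of $\xi$. The
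normal bundles of $\Pi$ and $\phi(\Pi)$ are trivial, so the map between
them is constant. Hence $\xi$ extends along $\Pi$ to a section of
$\ker d\phi$ whose $j$-th component is a vector field on $\Pi$ and whose
other components are constant. Every vector field on $\p^m$ has a zero. At
such a zero we get a nonzero vector in $\ker d\phi$ with fewer nonzero
components, a contradiction.

So $\phi$ is \'etale, and
$1=\chi(\o_{(\p^m)^\rho})=\deg\phi\cdot\chi(\o_X)$. Therefore $\phi$ is an
isomorphism. This completes the proof of (\ref{main.thm}).\qed
\end{say}

\end{document}
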